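\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\newcommand*{\PF}{\mathrm{PF}}
\newcommand*{\N}{\mathbb N}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\C}{\mathbb C}
\newcommand*{\FF}{\mathbb F_2}
\newcommand*{\EE}{\mathbb E}
\newcommand*{\B}{\mathcal B}
\newcommand*{\dn}{^{\downarrow}}
\newcommand*{\cstar}{\texorpdfstring{$C^*$\nobreakdash-\hspace{0pt}}{C*-}}

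\begin{document}

\title[Slow decay on a-T-menable groups]{Arbitrarily slow decay of positive definite functions on a-T-menable groups and ideal completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A countable group is a-T-menable if the constant function $1$ is a pointwise limit of positive definite functions vanishing at infinity. It has the integrable Haagerup property if these functions can be found in $\bigcup_{p<\infty}\ell^p$. We show that the second property is strictly stronger than the first, which settles a problem left open by the work of Buss, Echterhoff and Willett and of Samei and Wiersma. In fact, a-T-menability implies no rate of decay at all: for every null sequence we construct a finitely generated a-T-menable group on which \emph{every} positive definite function close to $1$ on the generators decays at least as slowly as that sequence.

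It follows that $c_0$ cannot be replaced by any smaller symmetric ideal in Brown and Guentner's \cstar{}algebraic characterization of a-T-menability. We deduce analogous statements for algebras of pseudofunctions and for finite von Neumann algebras.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a countable group and let $D$ be an ideal of $\ell^\infty(G)$. A unitary representation of $G$ is called a \emph{$D$-representation} if the matrix coefficients of a dense subspace of vectors belong to $D$. The supremum over these representations defines the \emph{ideal completion} $C^*_D(G)$ of Brown and Guentner \cite{BG}. They show that $G$ is amenable if and only if $C^*_{\ell^p}(G)=C^*(G)$ for some $p<\infty$, and that $G$ is a-T-menable if and only if $C^*_{c_0}(G)=C^*(G)$. Here $G$ is \emph{a-T-menable}, or has the \emph{Haagerup property}, if there are positive definite functions $\varphi_j\in c_0(G)$ with $\varphi_j\to 1$ pointwise (see \cite{CCJJV}).

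In the classical examples the functions $\varphi_j$ do much better than vanish at infinity. Haagerup's functions $g\mapsto \exp(-t|g|)$ on a free group of finite rank \cite{Haagerup} lie in $\ell^p$ for some $p$ depending on $t$, and this is behind Okayasu's theorem \cite{Okayasu} that the completions $C^*_{\ell^p}$, $2\le p\le\infty$, of a nonabelian free group are all different. The groups for which one can take $\varphi_j\in\bigcup_{p<\infty}\ell^p(G)$ were studied by Buss, Echterhoff and Willett in \cite{BEW}, and Samei and Wiersma \cite{SW} say that they have the \emph{integrable Haagerup property}. Besides amenable groups, they include all groups which carry a conditionally negative definite function whose sublevel sets grow at most exponentially, for instance finitely generated Coxeter groups and groups acting geometrically on CAT(0) cube complexes (see \cite{BG,BEW,SW}). By \cite[\S 4]{SW}, the property implies that $p\mapsto\|f\|_{C^*_{\ell^p}(G)}$ is continuous on $[1,\infty]$, and hence that a nonamenable group with this property has a continuum of exotic group \cstar{}algebras. As far as we know, it has remained open whether every a-T-menable group has the integrable Haagerup property.

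The known quantitative obstructions do not decide this. Austin \cite{Austin} and Olshanskii and Osin \cite{OO} have constructed a-T-menable groups on which all conditionally negative definite functions grow very slowly. But their groups are amenable, so $1$ is even a limit of finitely supported positive definite functions. Relative property (T) does give lower bounds for all positive definite functions near $1$, but it is incompatible with a-T-menability.

In this paper we show that the answer is negative, and that it stays negative for any other rate of decay. Write $\varphi\dn$ for the decreasing rearrangement of $|\varphi|$. Given any null sequence $(r_k)$, we construct a group $G$ with a finite generating set $S$ such that:
\begin{itemize}
\item[(S1)] $G$ is a-T-menable. It is a central extension of a lamplighter group $(\Z/2)\wr F$ over a free group $F$, and it is (locally finite)-by-free.
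\item[(S2)] If $\xi$ is a unit vector in a unitary representation $\pi$ of $G$ with $\|\pi(s)\xi-\xi\|\le10^{-3}$ for all $s\in S$, then $\varphi=\langle\pi(\cdot)\xi,\xi\rangle$ satisfies $\varphi\dn(k)\ge r_k$ for all large $k$.
\end{itemize}
This is Theorem \ref{thm-main}. For $r_k=1/\log(k+1)$ we obtain an a-T-menable group without the integrable Haagerup property. For this group, $p\mapsto\|f\|_{C^*_{\ell^p}(G)}$ jumps at $p=\infty$ for a suitable $f$, as it does for infinite Kazhdan groups. More generally, $c_0$ is the only symmetric ideal $D\subseteq c_0$ with $C^*_D(G)=C^*(G)$ for all a-T-menable groups $G$ (Corollary \ref{cor-ideal}).

The centre of $G$ contains a sequence of groups $Z_n$ of square matrices over $\FF$, whose sizes we are free to choose. The characters of $Z_n$ are again matrices. We arrange that each matrix of rank one occurs as a central character in a representation very close to the trivial one, whereas a central character of rank at least $2^{n+3}$ forces a uniform spectral gap. Random sums of $n$ matrices of rank one are sufficiently equidistributed to give (S1). On the other hand, all matrices of rank less than $2^{n+3}$ are biased on the elementary tensors, by an amount which does not depend on the size of the matrices, and this gives (S2).

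Several ingredients come from elsewhere. Central extensions of lamplighter groups with prescribed commutators go back to P.~Hall \cite{Hall}. Our proof of (S1) is a twisted version of the theorem of Cornulier, Stalder and Valette \cite{CSV} that $(\Z/2)\wr F$ is a-T-menable, phrased in terms of invariant percolation (compare \cite{MR}). The use of a very sparse set of characters which still looks like noise is familiar from the short code of \cite{short}. For the spectral gap we use the hitting property of walks on expanders \cite{AKS} and the rule by which a Pauli measurement changes a stabilizer group \cite{Gottesman}.

In the last two sections we pass to the free product $G*\Z$. We show that the conclusion then also holds for the larger completions $C^*(\PF_p^*)$ of \cite{SW} and for all representations with a tempered tensor power. We also deduce that no finite von Neumann algebra with separable predual and the Haagerup property contains all group factors with that property.

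\section{Some preliminaries on decay, projections and expanders}\label{sec-prelim}

All groups are countable and discrete, all representations are unitary, and $\lambda$ denotes the left regular representation. For a bounded function $f$ on a countably infinite set $X$ and $k\in\N=\{1,2,\dots\}$ we put
$$f\dn(k):=\sup\Big\{\min_{x\in E}|f(x)| : E\subseteq X,\ |E|=k\Big\}.$$
A \emph{symmetric ideal} is a nonzero linear subspace $D\subseteq c_0(\N)$ such that $x\in D$ and $y\dn\le x\dn$ imply $y\in D$. It contains all finitely supported sequences. On every infinite group $G$ it determines the ideal $\{f\in\ell^\infty(G): f\dn\in D\}$, which we also call $D$. Examples are $\ell^p$ for $p<\infty$, the union $\bigcup_{p<\infty}\ell^p$, and $c_0$.

It is convenient to fix the meaning of ``almost invariant'' once and for all.

\begin{definition}\label{def-almost}
Let $S$ be a finite subset of $G$ and let $\pi$ be a representation of $G$. A vector $\xi$ is \emph{almost $S$-invariant} if $\|\xi\|=1$ and $\|\pi(s)\xi-\xi\|\le 10^{-3}$ for all $s\in S$.
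\end{definition}

Consider the positive element $h_S:=\frac1{4|S|}\sum_{s\in S}(2+s+s^{-1})$ of $\C[G]$. It has norm one in $C^*(G)$, and for a unit vector $\xi$ we have
$\langle\pi(h_S)\xi,\xi\rangle=1-\frac1{4|S|}\sum_{s\in S}\|\pi(s)\xi-\xi\|^2$.
So if some dense subspace for $\pi$ contains no almost $S$-invariant vector, then
\begin{equation}\label{eq-gap}
\|\pi(h_S)\|\le 1-\frac{10^{-6}}{4|S|}.
\end{equation}

We need two elementary estimates. The first is a piece of the stabilizer formalism (see \cite{Gottesman}).

\begin{lemma}\label{lem-pauli}
Let $u_0,\dots,u_k$ be self-adjoint unitaries on a nonzero Hilbert space such that $u_iu_j=(-1)^{\omega_{ij}}u_ju_i$ for a matrix $\omega=(\omega_{ij})$ over $\FF$. Then the projections $q_i=\frac12(1+u_i)$ satisfy
$$\|q_0q_1\cdots q_k\|\le 2^{-\rk(\omega)/4}.$$
\end{lemma}

\begin{proof}
We view $\omega$ as a bilinear form on $\FF^{k+1}$ with basis $\epsilon_0,\dots,\epsilon_k$, and we write $W_j$ for the span of $\epsilon_0,\dots,\epsilon_j$. For $w\in\FF^{k+1}$ put $u(w)=u_0^{w_0}\cdots u_k^{w_k}$. Then
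$$u(w+w')=\pm u(w)u(w')\quad\text{and}\quad u(w)u(w')=(-1)^{\omega(w,w')}u(w')u(w).$$
Let $X_j=q_j\cdots q_0$. We construct subspaces $L_j\subseteq W_j$, of codimension $d_j$ say, such that $\|X_j\|\le2^{-d_j/2}$ and each $u(w)$ with $w\in L_j$ acts as a scalar on the range of $X_j$.

We start with $L_0=W_0$. Given $L_j$, let $L_j'=\{w\in L_j:\omega(w,\epsilon_{j+1})=0\}$ and $L_{j+1}=L_j'+\FF\epsilon_{j+1}$. For $w\in L_j'$ the unitary $u(w)$ commutes with $q_{j+1}$, so it is scalar on the range of $X_{j+1}$, and $u_{j+1}$ is the identity on that range. Hence $u(w)$ is scalar there for all $w\in L_{j+1}$. If $L_j'=L_j$, then $d_{j+1}=d_j$ and the norm estimate is clear. Otherwise $d_{j+1}=d_j+1$, and some $u(w)$ with $w\in L_j$ anticommutes with $u_{j+1}$. Every $\eta\ne0$ in the range of $X_j$ is an eigenvector of this $u(w)$, so that $\langle u_{j+1}\eta,\eta\rangle=0$ and $\|q_{j+1}\eta\|^2=\frac12\|\eta\|^2$. Thus $\|X_{j+1}\|\le2^{-d_{j+1}/2}$.

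We may assume that $X_k\neq0$. Then the $u(w)$ with $w\in L_k$ have a common eigenvector, so $\omega$ vanishes on $L_k\times L_k$. This gives $\rk(\omega)\le 2d_k$, and the lemma follows because $q_0\cdots q_k=X_k^*$.
\end{proof}

Next we fix the free group used in the rest of the paper. Let $K$ be a finite symmetric generating set of $\SL_3(\Z)$ which contains the identity. Since $\SL_3(\Z)$ has property (T) (see \cite[Chapter~1]{BHV}), there is $\kappa<1$ such that $\frac1{|K|}\sum_{g\in K}g$ has norm at most $\kappa$ in every representation without nonzero invariant vectors. Choose $j$ with $\kappa^j\le\frac18$ and $d:=|K|^j\ge128$. Let $F$ be the free group on $s_1,\dots,s_d$ and put $\Sigma=\{s_1^{\pm1},\dots,s_d^{\pm1}\}$. We map $F$ onto $\SL_3(\Z)$ by sending the generators to the $d$ products of $j$ elements of $K$. Then
$$A:=\frac1{2d}\sum_{s\in\Sigma}s$$
has norm at most $\frac18$ in every representation of $\SL_3(\Z)$ without nonzero invariant vectors.

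We regard $F$ as the vertex set of the tree with edges $\{x,xs\}$, $s\in\Sigma$. We write $|g|$ for the word length and $[x,x']$ for the set of vertices on the geodesic from $x$ to $x'$. If $p_1,\dots,p_R$ are distinct primes, then $\SL_3(\Z)$ maps onto
\begin{equation}\label{eq-Y}
Y=\SL_3(\Z/p_1)\times\dots\times \SL_3(\Z/p_R),
\end{equation}
so $F$ acts transitively on $Y$ by right multiplication. The second estimate is the hitting property of \cite{AKS}.

\begin{lemma}\label{lem-hitting}
Let $Y$ be as in \eqref{eq-Y} and let $U\subseteq Y$ with $|U|\le|Y|/8$. Among the elements $g\in F$ of length $\ell$, the proportion of those for which $y\cdot[e,g]\subseteq U$ for some $y\in Y$ is at most $2^{-\ell}|Y|$.
\end{lemma}

\begin{proof}
On $\ell^2(Y)$ the operator $A$ is the sum of the projection onto the constants and an operator of norm at most $\frac18$. Its compression $A_U$ to $\ell^2(U)$ therefore has norm at most $|U|/|Y|+\frac18\le\frac14$. The number of pairs consisting of a point of $Y$ and a word in $\Sigma^\ell$ for which the resulting path stays in $U$ is
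$$(2d)^\ell\langle A_U^\ell 1_U,1_U\rangle\le (d/2)^\ell\,|Y|.$$
There are at least $d^\ell$ elements of length $\ell$ in $F$.
\end{proof}

\section{Central extensions of a lamplighter group}\label{sec-groups}

Let $Z$ be a countable vector space over $\FF$ and let $c\colon F\to Z$ be a function with $c(e)=0$ and $c(g^{-1})=c(g)$ for all $g$. Fix a left-invariant total order on $F$. Let $\FF[F]$ be the vector space with basis $(\delta_x)_{x\in F}$, and define a bilinear map $b\colon\FF[F]\times\FF[F]\to Z$ by
$$b(\delta_x,\delta_{x'})=\begin{cases}c(x^{-1}x')&\text{if }x>x',\\ 0&\text{otherwise.}\end{cases}$$
Then $N=\FF[F]\times Z$ is a locally finite group for the product
$$(u,z)(u',z')=(u+u',\,z+z'+b(u,u')).$$
Since $b$ is invariant under left translations, $F$ acts on $N$ by automorphisms via $g\cdot(u,z)=(gu,z)$, and we put
$$G_c:=N\rtimes F.$$
The subgroup $Z=\{0\}\times Z$ is central in $G_c$, with quotient $(\Z/2)\wr F$. The elements $a_x=(\delta_x,0)$ and $a=a_e$ satisfy
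\begin{equation}\label{eq-relations}
a_x=xax^{-1},\qquad a_x^2=e,\qquad a_xa_{x'}=c(x^{-1}x')\,a_{x'}a_x .
\end{equation}
In particular, if the values of $c$ span $Z$, then $G_c$ is generated by
$$S:=\{a,s_1,\dots,s_d\}.$$

We now specify $Z$. Put
$$R_n:=2^{n+3}\qquad(n\in\N),$$
and let $(m_n)$ be any sequence of integers with $m_n\ge R_n+2$. \emph{The results of this section and the next hold for every such sequence.} Let
$$V_n=\FF^{m_n},\qquad Z_n=V_n\otimes V_n,\qquad Z=\bigoplus_{n\in\N}Z_n.$$
We identify the linear dual $Z_n^*$ with the space of bilinear forms on $V_n$, so that each $\chi\in Z_n^*$ has a rank. Let $\B_n\subseteq Z_n^*$ be the set of forms of rank at most one. For $\beta\in\B_n$ we choose pairwise distinct primes $p_\beta\ge2^{n+1}$, we put $Y_\beta=\SL_3(\Z/p_\beta)$, and we choose subsets $B_\beta\subseteq Y_\beta$ with
\begin{equation}\label{eq-density}
2^{-n-1}\le |B_\beta|/|Y_\beta|\le 2^{-n}.
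\end{equation}

\begin{definition}\label{def-compatible}
Let $\beta\in\B_n$. We say that $g\in F$ is \emph{$\beta$-admissible} if there is $y\in Y_\beta$ such that $y\cdot[e,g]$ does not meet $B_\beta$. We put
$$Z_n(g):=\{z\in Z_n:\beta(z)=0\text{ for all $\beta\in\B_n$ such that $g$ is $\beta$-admissible}\}.$$
A function $c=(c_n)_{n}\colon F\to Z$ as above is called \emph{compatible} if $c_n(g)\in Z_n(g)$ for all $n\in\N$ and $g\in F$.
\end{definition}

If $g$ is $\beta$-admissible with starting point $y$ and if $x,x'\in[e,g]$, then $x^{-1}x'$ is $\beta$-admissible with starting point $yx$. It follows that
\begin{equation}\label{eq-monotone}
Z_n(g^{-1})=Z_n(g)\quad\text{and}\quad Z_n(x^{-1}x')\subseteq Z_n(g)\quad\text{for all }x,x'\in[e,g].
\end{equation}

\begin{proposition}\label{prop-haagerup}
If $c$ is compatible, then $G_c$ is a-T-menable.
\end{proposition}

\begin{proof}
Fix an integer $j\ge2$. We define a random linear functional on $Z$ together with a random subset of $F$. Independently for all pairs $(n,i)$ with $n\ge j$ and $1\le i\le n$, let $\beta_{n,i}=f\otimes f'\in\B_n$, where $f,f'\in V_n^*$ are independent and uniform, and then let $y_{n,i}$ be a uniform point of $Y_{\beta_{n,i}}$. Independently of this, mark each vertex of $F$ independently with probability $1/j$. Put
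$$\chi(z)=\sum_{n\ge j}\sum_{i=1}^n\beta_{n,i}(z_n)\qquad\text{for }z=(z_n)_n\in Z.$$
Call $x\in F$ \emph{open} if $x$ is unmarked and $y_{n,i}\,x\notin B_{\beta_{n,i}}$ for all $(n,i)$. Translating the set of open vertices on the left by $g\in F$ amounts to translating the marks and replacing $y_{n,i}$ by $y_{n,i}\,g^{-1}$. So it does not change the joint distribution of this set and $\chi$. By \eqref{eq-density}, a given vertex fails to be open with probability at most
$$\theta_j:=\frac1j+\sum_{n\ge j}n2^{-n}.$$

For $g=(u,z)x\in G_c$, with $(u,z)\in N$ and $x\in F$, let $E(g)$ be the vertex set of the finite subtree spanned by $\{e,x\}\cup\supp u$. We define
$$\varphi_j(g):=\EE\big[(-1)^{\chi(z)}\,\mathbf 1\{\text{all vertices of $E(g)$ are open}\}\big].$$
For fixed $g$ and large $j$ we have $\chi(z)=0$, and hence $1\ge\varphi_j(g)\ge1-|E(g)|\theta_j$. Thus $\varphi_j\to1$ pointwise.

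Let us show that $\varphi_j$ is positive definite. Fix the random data and let $C$ be a connected component of the set of open vertices. If $x,x'\in C$, then $[x,x']\subseteq C$, so $x^{-1}x'$ is $\beta_{n,i}$-admissible for all $(n,i)$, with starting point $y_{n,i}\,x$. Since $c$ is compatible, we get $\chi(c(x^{-1}x'))=0$. Hence $\chi(b(u,u'))=0$ whenever $u$ and $u'$ are supported in $C$, which means that $(u,z)\mapsto(-1)^{\chi(z)}$ is a character of the subgroup $\{(u,z):\supp u\subseteq C\}$ of $N$. Its extension by zero is a positive definite function $\psi_C$ on $N$. Therefore
$$k(vx,v'x'):=\sum_C1_C(x)1_C(x')\,\psi_C(v^{-1}v')\qquad(v,v'\in N,\ x,x'\in F)$$
is a positive definite kernel on $G_c$. Write $v^{-1}v'=(u,z)$, so that
$$g:=(vx)^{-1}(v'x')=(x^{-1}u,z)\,x^{-1}x'.$$
The subtree spanned by $\{x,x'\}\cup\supp u$ is $xE(g)$. So $k(vx,v'x')$ equals $(-1)^{\chi(z)}$ if all vertices of $xE(g)$ are open, and it is zero otherwise. By translation invariance its expectation is $\varphi_j(g)$, and thus $\varphi_j$ is positive definite.

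It remains to see that $\varphi_j\in c_0(G_c)$. Let $g=(u,z)x$. The marks alone give
$$|\varphi_j(g)|\le(1-1/j)^{|E(g)|}.$$
Suppose that $z_n\ne0$ for some $n\ge j$. Then $\beta_{n,i}(z_n)=1$ with probability $\frac12(1-2^{-\rk z_n})$, so each of the two values of $\beta_{n,i}(z_n)$ has probability at most $\frac34$. Consequently
$$\Big|\EE\big[(-1)^{\beta_{n,i}(z_n)}\,\mathbf 1\{y_{n,i}E(g)\cap B_{\beta_{n,i}}=\emptyset\}\big]\Big|\le\tfrac34\qquad(1\le i\le n).$$
By independence, $\varphi_j(g)$ is the product of these $n$ expectations and a number of modulus at most one. Hence $|\varphi_j(g)|\le(3/4)^n$. So a positive lower bound on $|\varphi_j(g)|$ bounds both $|E(g)|$ and the indices $n$ with $z_n\neq0$, and this leaves only finitely many $g$.
\end{proof}

\section{Representations with central characters of large rank}\label{sec-gap}

In this section we choose $c$. For $\chi\in Z_n^*$ let
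$P_\chi=|Z_n|^{-1}\sum_{z\in Z_n}(-1)^{\chi(z)}z$
be the corresponding central projection of $\C[G_c]$, and put
$$P_n:=\sum_{\chi\in Z_n^*,\ \rk\chi<R_n}P_\chi,\qquad q:=\frac{1+a}2,\qquad T:=qAq=\frac1{2d}\sum_{s\in\Sigma}q\,s\,q .$$
The element $T$ is self-adjoint. The point of the following result is that its constant depends neither on $n$ nor on the sequence $(m_n)$.

\begin{proposition}\label{prop-gap}
There is a compatible function $c\colon F\to Z$ whose values span $Z$ and for which
$$\|T(1-P_n)\|_{C^*(G_c)}\le0.992\qquad\text{for all }n\in\N.$$
\end{proposition}

\begin{corollary}\label{cor-lowrank}
With $c$ as in the proposition, every almost $S$-invariant vector $\xi$ in a representation $\pi$ of $G_c$ satisfies $\|\pi(1-P_n)\xi\|\le\frac14$ for all $n\in\N$.
\end{corollary}

\begin{proof}
We have $\|\pi(q)\xi-\xi\|\le\frac12\cdot10^{-3}$, and hence $\|\pi(1-T)\xi\|\le2\cdot10^{-3}$. Since $P_n$ is central,
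$$0.008\,\|\pi(1-P_n)\xi\|\le\|\pi(1-T)\pi(1-P_n)\xi\|\le2\cdot10^{-3}.\qedhere$$
\end{proof}

The proposition rests on a random choice of the components $c_n$, which we make first. For $w\in F$ and $0\le i\le|w|$ let $w_i$ be the vertex of $[e,w]$ with $|w_i|=i$. Given a function $c_n\colon F\to Z_n$, a form $\chi\in Z_n^*$ and an element $w$ of length $3\ell$, we consider the $\ell\times\ell$ matrix over $\FF$
\begin{equation}\label{eq-matrix}
M(\chi,w):=\Big(\chi\big(c_n(w_{\ell-i}^{-1}\,w_{2\ell+j})\big)\Big)_{1\le i,j\le\ell}.
\end{equation}
Note that the element $w_{\ell-i}^{-1}w_{2\ell+j}$ has length $\ell+i+j$.

\begin{lemma}\label{lem-random}
Fix $n\in\N$. For every sufficiently large $\ell$ there is a function $c_n\colon F\to Z_n$ with the following properties:
\begin{enumerate}
\item $c_n(g)=c_n(g^{-1})\in Z_n(g)$ for all $g$, and $c_n(g)=0$ unless $\ell<|g|\le3\ell$.
\item The values of $c_n$ span $Z_n$.
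\item For every $\chi\in Z_n^*$ with $\rk\chi\ge R_n$, the average of $2^{-\rk M(\chi,w)/4}$ over all $w\in F$ of length $3\ell$ is at most $0.94^\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For all integers $k$ with $\ell<k\le3\ell$ and all subspaces $W\subseteq Z_n$, choose $\zeta(k,W)\in W$ uniformly and independently. Put
$$c_n(g)=\zeta(|g|,Z_n(g))\quad\text{if }\ell<|g|\le3\ell,$$
and $c_n(g)=0$ otherwise. Then (1) holds by \eqref{eq-monotone}. We show that the probabilities of (2) and (3) tend to one as $\ell\to\infty$.

For (2), note that the positive words in $s_1,\dots,s_d$ map onto each of the finite groups $Y_\beta$, and that $B_\beta\neq\emptyset$. Run through the finitely many pairs $(\beta,y)$ with $\beta\in\B_n$ and $y\in Y_\beta$, and each time extend the positive word constructed so far to one which moves $y$ into $B_\beta$. We end with a positive word $g_0$ which is not $\beta$-admissible for any $\beta\in\B_n$. By \eqref{eq-monotone}, every positive word $g$ beginning with $g_0$ has $Z_n(g)=Z_n$. So for $\ell\ge|g_0|$ the $2\ell$ independent uniform vectors $\zeta(k,Z_n)$ are values of $c_n$. They lie in a common hyperplane with probability at most $|Z_n|\,2^{-2\ell}$.

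For (3), call an element $w$ of length $3\ell$ \emph{good} if its middle third $w_\ell^{-1}w_{2\ell}$ is $\beta$-admissible for fewer than $R_n$ forms $\beta\in\B_n$. If $I\subseteq\B_n$ has $R_n$ elements, then by \eqref{eq-density} the set $U_I=\prod_{\beta\in I}(Y_\beta\setminus B_\beta)$ has density at most
$$(1-2^{-n-1})^{R_n}\le\exp(-4)<\tfrac18$$
in $Y_I=\prod_{\beta\in I}Y_\beta$. An element $g$ is $\beta$-admissible for all $\beta\in I$ exactly if $y\cdot[e,g]\subseteq U_I$ for some $y\in Y_I$. The middle third of a uniform element of length $3\ell$ is a uniform element of length $\ell$. So Lemma \ref{lem-hitting} shows that the proportion of elements $w$ which are not good is at most $C_n2^{-\ell}$, where $C_n=\sum_I|Y_I|$ does not depend on $\ell$.

Now fix a good element $w$ and a form $\chi$ with $\rk\chi\ge R_n$, and write $M=M(\chi,w)$. The annihilator of $Z_n(w_\ell^{-1}w_{2\ell})$ is spanned by fewer than $R_n$ forms of rank at most one, so it does not contain $\chi$. By \eqref{eq-monotone}, the form $\chi$ is then nonzero on each of the spaces $W_i=Z_n(w_{\ell-i}^{-1}w_{2\ell+i})$. Let $\mathcal F_i$ be the $\sigma$-algebra generated by the variables $\zeta(k,W)$ with $k<\ell+2i$. We conclude that the diagonal entry
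$$M_{ii}=\chi\big(\zeta(\ell+2i,W_i)\big)$$
is a fair random bit which is independent of $\mathcal F_i$. All other entries of the upper left $i\times i$ corner of $M$ are $\mathcal F_i$-measurable.

We build an invertible principal submatrix of $M$ greedily. Let $J_0=\emptyset$. Let $J_i=J_{i-1}\cup\{i\}$ if the principal minor of $M$ with this index set is nonzero, and let $J_i=J_{i-1}$ otherwise. The set $J_{i-1}$ is $\mathcal F_i$-measurable and its minor equals $1$. Hence the minor for $J_{i-1}\cup\{i\}$ is the sum of $M_{ii}$ and an $\mathcal F_i$-measurable term, so it is nonzero with conditional probability $\frac12$. Thus $|J_\ell|$ has the binomial distribution with parameters $\ell$ and $\frac12$. Since $\rk M\ge|J_\ell|$, we obtain
$$\EE\big[2^{-\rk M/4}\big]\le\Big(\frac{1+2^{-1/4}}2\Big)^\ell\le0.93^\ell.$$
For each $\chi$ of rank at least $R_n$, the average in (3) therefore has expectation at most $C_n2^{-\ell}+0.93^\ell$. By Markov's inequality, (3) fails with probability at most
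$$|Z_n|\,\frac{C_n2^{-\ell}+0.93^\ell}{0.94^\ell},$$
and this tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gap}]
Choose functions $c_n$ as in Lemma \ref{lem-random}, for lengths $\ell_n\ge2$ with $\ell_{n+1}\ge3\ell_n$. Their supports are pairwise disjoint. So $c=(c_n)_n$ is a compatible function from $F$ to $Z$, and its values span $Z$.

Fix $n$ and put $\ell=\ell_n$. It suffices to show that $\|\pi(T)\|\le0.992$ for every irreducible representation $\pi$ of $G_c$ with $\pi(P_n)=0$. By Schur's lemma there is a linear functional $\tilde\chi$ on $Z$ with $\pi(z)=(-1)^{\tilde\chi(z)}$ for $z\in Z$, and its restriction $\chi$ to $Z_n$ has rank at least $R_n$.

Let $k=6\ell$ and let $e=x_0,x_1,\dots,x_k$ be the simple random walk on $F$. With $q_x=xqx^{-1}=\frac12(1+a_x)$ we have
$$T^k=\EE\big[q_{x_0}q_{x_1}\cdots q_{x_k}\,x_k\big].$$
By \eqref{eq-relations}, Lemma \ref{lem-pauli} applies to the unitaries $\pi(a_{x_i})$ with the matrix
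$\omega=\big(\tilde\chi(c(x_i^{-1}x_j))\big)_{0\le i,j\le k}$.
As $T$ is self-adjoint, we get
\begin{equation}\label{eq-power}
\|\pi(T)\|^k=\|\pi(T^k)\|\le\EE\big[2^{-\rk(\omega)/4}\big].
\end{equation}

Given the past, each step of the walk decreases the word length with probability at most $1/(2d)\le4^{-4}$. If $|x_k|<3\ell$, then more than $k/4$ of the steps do so. This has probability at most $2^k(4^{-4})^{k/4}=2^{-k}$.

Conditioned on $|x_k|\ge3\ell$, the vertex $w\in[e,x_k]$ of length $3\ell$ is uniformly distributed, and the walk visits all of $w_0,\dots,w_{3\ell}$. The elements of $F$ which occur in \eqref{eq-matrix} have lengths in $(\ell,3\ell]$, where $c$ agrees with $c_n$. Hence, up to the order of rows and columns, $M(\chi,w)$ is a submatrix of $\omega$, and $\rk\omega\ge\rk M(\chi,w)$. Combining \eqref{eq-power} with Lemma \ref{lem-random}(3) and $\ell\geq2$, we arrive at
$$\|\pi(T)\|^{6\ell}\le2^{-6\ell}+0.94^\ell\le0.95^\ell\le0.992^{6\ell}.\qedhere$$
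\end{proof}

\section{Slow decay and ideal completions}\label{sec-main}

From now on $G=G_c$ with $c$ as in Proposition \ref{prop-gap}. For every choice of $(m_n)$ this group is generated by $S$, and it is a-T-menable by Proposition \ref{prop-haagerup}. We come to our main result.

\begin{theorem}\label{thm-main}
Let $(r_k)$ be a sequence of positive numbers tending to zero. If $(m_n)$ grows fast enough, then the finitely generated a-T-menable group $G$ has the following property. There is $k_1\in\N$ such that, for every representation $\pi$ of $G$ and every almost $S$-invariant vector $\xi$, the function $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$ satisfies
$$\varphi\dn(k)\ge r_k\qquad\text{for all }k>k_1.$$
\end{theorem}

\begin{corollary}\label{cor-ideal}
For every symmetric ideal $D\ne c_0$ there is a finitely generated a-T-menable group $G$ whose trivial representation does not extend to $C^*_D(G)$. In particular, there is a finitely generated a-T-menable group $G$ with
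$$\sup_{p<\infty}\|h_S\|_{C^*_{\ell^p}(G)}<\|h_S\|_{C^*(G)},$$
and this group does not have the integrable Haagerup property.
\end{corollary}

For the proofs, let $\nu_n$ be the distribution of $v\otimes v'\in Z_n$, where $v,v'\in V_n$ are independent and uniform. We view $\nu_n$ as a self-adjoint element of $\C[G]$. Over $\FF$ a nonzero elementary tensor determines its two factors, so
\begin{equation}\label{eq-atoms}
\nu_n(z)\le2^{1-m_n}\qquad\text{for all }z\in Z_n.
\end{equation}
For $\chi\in Z_n^*$ the mean of $(-1)^{\chi(v\otimes v')}$ is the probability that $\chi(v\otimes\,\cdot\,)=0$, which is $2^{-\rk\chi}$. In other words,
\begin{equation}\label{eq-fourier}
\nu_n=\sum_{\chi\in Z_n^*}2^{-\rk\chi}P_\chi .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Put $k_n=2^{m_n-R_n-2}$. The numbers $R_n$ were fixed in advance. So we may require that $(k_n)$ is strictly increasing and that
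$$r_k\le2^{-R_{n+1}-1}\qquad\text{for all }n\in\N\text{ and }k>k_n.$$
Let $\xi$ and $\varphi$ be as in the theorem. By \eqref{eq-fourier} we have $\nu_n\ge2^{1-R_n}P_n$, so Corollary \ref{cor-lowrank} gives
$$\sum_{z\in Z_n}\nu_n(z)\varphi(z)\ge2^{1-R_n}\|\pi(P_n)\xi\|^2\ge2^{1-R_n}\cdot\tfrac{15}{16}\ge2^{-R_n}.$$
Since $|\varphi|\le1$, the set of all $z\in Z_n$ with $|\varphi(z)|\ge2^{-R_n-1}$ has $\nu_n$-measure at least $2^{-R_n-1}$. By \eqref{eq-atoms} it has at least $k_n$ elements. Thus $\varphi\dn(k_n)\ge2^{-R_n-1}$ for all $n$. Given $k>k_1$, choose $n$ with $k_n<k\le k_{n+1}$. Then
$$\varphi\dn(k)\ge\varphi\dn(k_{n+1})\ge2^{-R_{n+1}-1}\ge r_k.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ideal}]
Choose $x\in c_0\setminus D$. Then $r=x\dn$ is a positive null sequence which does not lie in $D$, and we apply the theorem to it. If the coefficient $\varphi$ of an almost $S$-invariant vector belonged to $D$, then $r$ would be dominated by the sum of $\varphi\dn$ and a finitely supported sequence, and hence $r\in D$. So every $D$-representation has a dense subspace without almost $S$-invariant vectors, and \eqref{eq-gap} gives
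$$\|h_S\|_{C^*_D(G)}\le1-\frac{10^{-6}}{4|S|}.$$
The trivial representation sends $h_S$ to $1$, which proves the first assertion. For the second take $D=\bigcup_{p<\infty}\ell^p$. Finally, suppose that positive definite functions $\varphi_j\in D$ converge to $1$ pointwise. By the GNS construction, $\varphi_j/\varphi_j(e)$ is then the coefficient of an almost $S$-invariant vector for large $j$, which we have just excluded.
\end{proof}

\begin{remark}\label{rem-sharp}
The group in Theorem \ref{thm-main} has to depend on the sequence. Indeed, on any a-T-menable group choose positive definite functions $\varphi_j\in c_0$ with $\varphi_j(e)=1$ and $\varphi_j\to1$. Then $r_k=1/k+\sum_j2^{-j}\varphi_j\dn(k)^{1/2}$ is a null sequence with $\varphi_j\dn(k)=o(r_k)$ for each $j$.
\end{remark}

\section{Norms of random walks and pseudofunctions}\label{sec-pf}

The decay of a representation $\pi$ can also be measured by comparing $\|\pi(\mu)\|$ with $\|\lambda(\mu)\|$ for probability measures $\mu$. This comparison does not see amenable subgroups such as $Z$. To obtain an obstruction of this kind we pass to the free product
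$$\Gamma:=G*\langle t\rangle,\qquad\langle t\rangle\cong\Z,$$
with generating set $S'=S\cup\{t\}$. Free products of a-T-menable groups are a-T-menable (see \cite[Chapter~6]{CCJJV}), so $\Gamma$ is a-T-menable.

\begin{theorem}\label{thm-walk}
The probability measures $\mu_n=\nu_n\,t\,\nu_n\in\C[\Gamma]$ satisfy
$$\|\lambda(\mu_n)\|\le2^{(3-m_n)/2}\qquad\text{and}\qquad\|\pi(\mu_n)\|\ge4^{-R_n}$$
for all $n\in\N$ and every representation $\pi$ of $\Gamma$ which has an almost $S'$-invariant vector.
\end{theorem}

\begin{proof}
Let $W_+$ and $W_-$ be the sets of elements of $\Gamma$ whose normal form begins with a positive and a negative power of $t$, respectively, and let $Q_\pm$ be the projection onto $\ell^2(W_\pm)$. For either sign the sets $gW_\pm$, $g\in G$, are pairwise disjoint. Hence
$$\|Q_\pm\lambda(\nu_n)\|=\|\lambda(\nu_n)Q_\pm\|=\|\nu_n\|_2\le2^{(1-m_n)/2}$$
by \eqref{eq-atoms}. Since $t(\Gamma\setminus W_-)\subseteq W_+$, we have $\lambda(t)=\lambda(t)Q_-+Q_+\lambda(t)(1-Q_-)$, and the first inequality follows.

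Let $\xi$ be an almost $S'$-invariant vector for $\pi$. By Corollary \ref{cor-lowrank},
$$\|\pi(P_ntP_n)\|\ge|\langle\pi(t)\xi,\xi\rangle|-2\|\pi(1-P_n)\xi\|\ge\tfrac14 .$$
By \eqref{eq-fourier}, the element $\eta_n=\sum_{\rk\chi<R_n}2^{\rk\chi}P_\chi$ satisfies $\eta_n\nu_n=\nu_n\eta_n=P_n$. Its norm is at most $2^{R_n-1}$. As $P_ntP_n=\eta_n\mu_n\eta_n$, we get $\frac14\le4^{R_n-1}\|\pi(\mu_n)\|$.
\end{proof}

For $2\le p<\infty$ the Banach $*$-algebra $\PF_p^*(\Gamma)$ is the completion of $\ell^1(\Gamma)$ in the larger of the convolution norms on $\ell^p(\Gamma)$ and $\ell^{p/(p-1)}(\Gamma)$. Its enveloping \cstar{}algebra $C^*(\PF_p^*(\Gamma))$ surjects canonically onto $C^*_{\ell^p}(\Gamma)$ by \cite[\S 3]{SW}. So the following corollary strengthens the second assertion of Corollary \ref{cor-ideal}.

\begin{corollary}\label{cor-pf}
Assume that $m_n/R_n\to\infty$. Let $\pi$ be a representation of $\Gamma$ which extends to $\PF_p^*(\Gamma)$ for some $p\in[2,\infty)$, or which has a tensor power that is weakly contained in $\lambda$. Then $\pi$ has no almost $S'$-invariant vector. In particular,
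$$\sup_{2\le p<\infty}\|h_{S'}\|_{C^*(\PF_p^*(\Gamma))}<\|h_{S'}\|_{C^*(\Gamma)}.$$
\end{corollary}

\begin{proof}
In both cases there is $\theta>0$ with $\|\pi(\mu)\|\le\|\lambda(\mu)\|^\theta$ for all probability measures $\mu$ on $\Gamma$. In the first case the Riesz--Thorin theorem gives $\theta=2/p$. In the second case this is Nevo's spectral transfer \cite{Nevo}. If $\pi^{\otimes k}$ is weakly contained in $\lambda$, then so is $\pi^{\otimes k}\otimes\bar\pi^{\otimes k}$ by Fell's absorption principle, and for unit vectors $\xi,\xi'$ Jensen's inequality yields
$$|\langle\pi(\mu)\xi,\xi'\rangle|^{2k}\le\sum_{g\in\Gamma}\mu(g)\,|\langle\pi(g)\xi,\xi'\rangle|^{2k}\le\|\lambda(\mu)\|.$$
If $\pi$ had an almost $S'$-invariant vector, Theorem \ref{thm-walk} would give $\theta(m_n-3)\le4R_n$ for all $n$, which contradicts our assumption. The last assertion follows from \eqref{eq-gap}.
\end{proof}

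\section{Finite von Neumann algebras}\label{sec-vn}

Let $\mathcal M$ be a von Neumann algebra with separable predual and a faithful normal tracial state $\tau$. It has the \emph{Haagerup property} if there are normal, unital, $\tau$-preserving completely positive maps $\Phi_j\colon\mathcal M\to\mathcal M$, $j\in\N$, whose extensions $T_j$ to $L^2(\mathcal M,\tau)$ are compact and converge strongly to the identity. The von Neumann algebra of a group has this property exactly if the group is a-T-menable (see \cite{Choda,Jolissaint}). Ozawa \cite{Ozawa} used property (T) to show that there is no separable universal II$_1$-factor. Theorem \ref{thm-main} has a similar consequence inside the class of algebras with the Haagerup property.

\begin{corollary}\label{cor-vn}
If $(\mathcal M,\tau)$ has the Haagerup property, then there is a finitely generated a-T-menable group $\Gamma$ such that $L(\Gamma)$ is a \textup{II}$_1$-factor which does not embed unitally into $\mathcal M$.
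\end{corollary}

\begin{proof}
Let $\sigma_j(k)\in[0,1]$ be the mean of the $k$ largest singular values of $T_j$. Since $T_j$ is compact, $\sigma_j(k)\to0$ as $k\to\infty$. Therefore
$$r_k:=\frac1k+\sum_{j\in\N}2^{-j}\sigma_j(k)^{1/2}$$
is a null sequence, and for each $j$ we have $r_k>\sigma_j(k)$ for all large $k$. Let $G$ be the group given by Theorem \ref{thm-main} for this sequence. The free product $\Gamma=G*\Z$ has infinite conjugacy classes, so $L(\Gamma)$ is a II$_1$-factor.

Suppose that $L(\Gamma)\subseteq\mathcal M$ unitally. Then $\tau$ restricts to the canonical trace, so the unitaries $u_g$, $g\in G$, are orthonormal in $L^2(\mathcal M,\tau)$. As in \cite{Choda}, consider the functions
$$\varphi_j(g)=\tau(\Phi_j(u_g)u_g^*)=\langle T_ju_g,u_g\rangle\qquad(g\in G).$$
They are positive definite, because $\varphi_j(g^{-1}g')=\tau(u_g\Phi_j(u_g^*u_{g'})u_{g'}^*)$ and $\Phi_j$ is completely positive. Moreover $\varphi_j(e)=1$ and $\varphi_j\to1$ pointwise. Hence some $\varphi_j$ is the coefficient of an almost $S$-invariant vector, and so $\varphi_j\dn(k)\ge r_k$ for large $k$. On the other hand, Ky Fan's inequality gives $\sum_{g\in E}|\langle T_ju_g,u_g\rangle|\le k\,\sigma_j(k)$ for every set $E\subseteq G$ with $k$ elements. Thus $\varphi_j\dn(k)\le\sigma_j(k)<r_k$ for large $k$, a contradiction.
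\end{proof}

\begin{remark}
The slow decay in Theorem \ref{thm-main} is caused entirely by the centre. If we keep only the marks in the proof of Proposition \ref{prop-haagerup}, we obtain the positive definite functions $g\mapsto(1-1/j)^{|E(g)|}$ on $G/Z=(\Z/2)\wr F$. The number of elements of $G/Z$ with $|E(g)|=k$ grows only exponentially in $k$, so each of these functions lies in some $\ell^p$ with $p<\infty$. Hence $G/Z$ has the integrable Haagerup property, and this property can be lost in a central extension which remains a-T-menable.
\end{remark}

\end{document}
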